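\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}

\title{The Linear Programming Bound for Sphere Packing\\
Is Sharp Only in Dimensions 1, 2, 8, and 24}
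\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Cohn--Elkies linear programming (LP) bound is strictly larger than the optimal sphere packing density in every dimension other than $1$, $2$, $8$, and $24$. The theorem concerns arbitrary packings, and it was previously known in eight dimensions. We start from an idea of Salmon: flexibility of the optimal configurations forces a magic function to be band-limited, and it then has too many zeros. We use this to prove a crystallization theorem. If the bound is sharp in a dimension $d\geq5$, then the configurations satisfying complementary slackness are finite in number up to isometry, and all of them are periodic. A Fourier uniqueness theorem then shows that they are even unimodular lattices, and an alternating Poisson summation formula leaves only $d=8$ and $d=24$.
\end{abstract}

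\section{Introduction}

Let $\Delta_d$ be the largest fraction of $\R^d$ that can be covered by congruent balls with disjoint interiors. Cohn and Elkies~\cite{CE03} bounded $\Delta_d$ from above by the value $\LP_d$ of a linear program. The two numbers agree for $d=1$, for $d=8$ (Viazovska~\cite{Via17}), and for $d=24$ (Cohn et al.~\cite{CKMRV17}), and a recent preprint~\cite{OAI26} proves that they agree for $d=2$. It is a well-known conjecture that they agree in no other dimension; see the introductions of \cite{CdLS22,DDV,Li}.

Progress has come one dimension at a time, by computing a lower bound for $\LP_d$ that exceeds an upper bound for $\Delta_d$. The dual bounds of Cohn and Triantafillou~\cite{CT22}, together with the three-point bounds of Cohn, de Laat, and Salmon~\cite{CdLS22}, settled $d=12$ and $16$. Li~\cite{Li} settled $d=3,4,5$, de Courcy-Ireland, Dostert, and Viazovska~\cite{DDV} settled $d=6$, and Huang et al.~\cite{Epi26} recently reported certificates for $d=10$ and $11$. In some further dimensions up to $36$, the bound is known to exceed the best packing found so far~\cite{CT22,Jum26,Li}, which leaves open that a better packing attains it.

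In this paper we prove the conjecture.

\begin{theorem}[Non-sharpness]\label{thm:main}
If $d\notin\{1,2,8,24\}$, then $\Delta_d<\LP_d$.
\end{theorem}

Our argument covers all $d\geq5$, and for $d=3,4$ we quote~\cite{Li}. It is a proof by contradiction and gives no estimate for $\LP_d-\Delta_d$.

\begin{table}[htbp]
\centering\footnotesize
\caption{Sharpness of the linear programming bound.}
\vspace{0.5em}
\begin{tabular}{ccc}
\toprule
Dimension & Sharp & Reference\\
\midrule
$1,\ 8,\ 24$ & yes & \cite{CE03,Via17,CKMRV17}\\
$2$ & yes & \cite{OAI26}\\
$3,\ 4,\ 5,\ 6,\ 10,\ 11,\ 12,\ 16$ & no & \cite{Li,DDV,Epi26,CT22,CdLS22}\\
all others & no & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

The main obstacle is that an optimal packing has no known structure. Periodic packings approach $\Delta_d$, but they are not known to attain it, so excluding lattices or periodic packings would not prove the theorem. We overcome this with the mechanism of Salmon's collapse theorem for $E_6$ over $D_4$ \cite[Section~4.1]{Sal26}. There, the freedom to recolor an optimal configuration produces whole lines of Fourier zeros. The nontrivial channels of a magic function are therefore band-limited, and they vanish because they have superlinearly many zeros. We apply this reasoning to the magic function itself. As that function cannot vanish, the optimal configurations cannot be flexible. Their contact graphs must be connected, and each configuration is determined by its behavior far inside a half-space.

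We also show that every center is the average of the centers it touches. Small deformations are thus harmonic functions on the contact graph, and a Liouville theorem turns the two rigidity statements into periodicity (Theorem~\ref{thm:periodic}). The rest of the proof counts zeros more finely. It uses a variant of the uniqueness theorem of Kulikov, Nazarov, and Sodin~\cite{KNS} for radial functions with double zeros.

\paragraph{Outline of the paper.} Section~\ref{sec:tight} derives complementary slackness for arbitrary packings and its local consequences. Section~\ref{sec:periodic} proves the crystallization theorem. Section~\ref{sec:lattice} reduces the problem to even unimodular lattices, and Section~\ref{sec:even} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:unique} proves the Fourier uniqueness theorem used in Sections~\ref{sec:lattice} and~\ref{sec:even}.

\paragraph{Use of artificial intelligence.} This paper was written by an AI system. Its numerical estimates are confined to Section~\ref{sec:even} and can be checked with a calculator.

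\section{The Linear Program and Its Tight Configurations}\label{sec:tight}

We write $B(p,R)$ for a closed ball and put $B_R=B(0,R)$, $k=d/2$, and $Q(x)=|x|^2/2$. The Fourier transform is $\wh f(\xi)=\int f(x)e^{-2\pi i\ip x\xi}dx$. For radial $f$ we write $f(t)$ for the value at radius $t$, and we define $F$ and $G$ by
\[
 f=F\circ Q,\qquad \wh f=G\circ Q.
\]
The letters $C,c$ denote positive constants that may change from line to line.

\subsection{The magic function}

The number $\LP_d$ is the infimum of $\vol(B_{r/2})f(0)/\wh f(0)$ over $r>0$ and continuous integrable $f:\R^d\to\R$ with $\wh f\geq0$, $\wh f(0)>0$, and $f(x)\leq0$ for $|x|\geq r$. For such $f$ the transform $\wh f$ is integrable. The infimum is attained (\cite[Proposition~A.1]{CdLS22}; see also \cite[Theorem~2]{Sal26}).

\emph{From here to the end of Section~\ref{sec:even} we assume that $d\geq5$ and $\Delta_d=\LP_d$.} After averaging over rotations and rescaling, we may fix a radial optimizer $f$ with
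\[
 f(0)=\wh f(0)=1,\qquad \wh f\geq0,\qquad f(x)\leq0\quad(|x|\geq r).
\]
Sharpness says that the supremum of the number of points per unit volume, over all $r$-separated sets, is $1$. We do not know that $f$ is a Schwartz function, but it has the following regularity, as does any continuous radial $f$ with $f,\wh f\in L^1(\R^d)$.

\begin{lemma}[Radial derivatives]\label{lem:radial}
We have $F\in C^2(0,\infty)$. If $\int|\xi|^2|\wh f|<\infty$, then $F'$ is bounded, and for every integer $0\leq j\leq k+\frac32$ we have $F\in C^j(0,\infty)$ and $|F^{(j)}(s)|\leq Cs^{1/4-(k+j)/2}$. The same holds with the roles of $f$ and $\wh f$ exchanged.
\end{lemma}

\begin{proof}
Fourier inversion reads $F(s)=\int_0^\infty G(t)K_k(st)t^{k-1}dt$, where $K_\kappa(u)=2\pi u^{(1-\kappa)/2}J_{\kappa-1}(4\pi\sqrt u)$. These kernels are bounded and satisfy $K_\kappa'=-2\pi K_{\kappa+1}$ and $|K_\kappa(u)|\leq Cu^{1/4-\kappa/2}$. The $j$th derivative of the integrand is therefore at most
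\[
 C\,|G(t)|\min\big(t^{k+j-1},\ s^{1/4-(k+j)/2}\,t^{(k+j)/2-3/4}\big)
\]
in absolute value. The last exponent is at most $k-1$ when $j\leq2$, and at most $k$ when $j\leq k+\frac32$.
\end{proof}

\subsection{Complementary slackness}

For an $r$-separated set $P$ put $\omega_P=\sum_{x\in P}\delta_x$. Vague convergence of these measures makes the $r$-separated sets a compact metrizable space.

Let $\Omega_n$ be balls with radii tending to infinity, and let $Y_n\subset\Omega_n$ be $r$-separated sets with $\#Y_n/\vol\Omega_n\to1$. Such sequences exist by sharpness. Put $\eta_n=\omega_{Y_n}-\mathbf 1_{\Omega_n}dx$. If $h$ is real, continuous, and integrable with $\wh h\geq0$, then
\begin{equation}\label{eq:basic}
 0\leq\int\wh h\,|\wh{\eta_n}|^2
 =\sum_{x,y\in Y_n}h(x-y)-\big(\wh h(0)+o(1)\big)\vol\Omega_n .
\end{equation}
To see this, expand $\iint h(x-y)\,d\eta_n\,d\eta_n$, and note that $h*\mathbf 1_{\Omega_n}$ is bounded and is close to $\wh h(0)$ at points of $\Omega_n$ far from the boundary. Taking $h=f$ gives
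\begin{equation}\label{eq:slack}
 \sum_{x\neq y\in Y_n}|f(x-y)|+\int\wh f\,|\wh{\eta_n}|^2=o(\vol\Omega_n).
\end{equation}

\begin{definition}[Tight configurations]
An $r$-separated set $P$ is \emph{tight} if $f(x-y)=0$ for all distinct $x,y\in P$, and $f*\omega_P=1$ almost everywhere. Let $\X$ be the set of tight configurations.
\end{definition}

\begin{proposition}[Existence]\label{prop:exist}
The set $\X$ is nonempty, compact, and invariant under isometries. Each $P\in\X$ has $(1+o(1))\vol\Omega$ points in every large ball $\Omega$, and
\begin{equation}\label{eq:spectrum}
 \psi*\omega_P\equiv\wh\psi(0)\qquad\text{whenever }\wh\psi\in C_c^\infty(\{\wh f\neq0\}).
\end{equation}
\end{proposition}

\begin{proof}
For $r$-separated $P$ we have $\sum_{y\in P,\,|y|>T}\int_{B_R}|f(z-y)|\,dz\leq C_R\int_{|x|>T-R}|f|$. Hence $P\mapsto f*\omega_P$ is continuous into $L^1_{\rm loc}$, and $\X$ is closed. Invariance is clear.

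Since $\wh f$ is bounded, \eqref{eq:slack} gives $\|f*\eta_n\|_2^2=o(\vol\Omega_n)$. Choose $z$ uniformly at random in $\Omega_n$. For fixed $R$, both
\[
 \int_{B(z,R)}|f*\omega_{Y_n}-1|\qquad\text{and}\qquad\sum_{x\neq y\in Y_n\cap B(z,R)}|f(x-y)|
\]
tend to $0$ in probability. A diagonal argument gives points $z_n$ such that a subsequence of $Y_n-z_n$ converges to a tight configuration.

For $P\in\X$ we have $\vol\Omega=\int f(x)\,\#(P\cap(\Omega-x))\,dx=\#(P\cap\Omega)+o(\vol\Omega)$, by dominated convergence. Finally, Wiener's lemma writes any $\psi$ as in \eqref{eq:spectrum} in the form $\beta*f$ with $\beta\in L^1$, and then $\psi*\omega_P=\int\beta=\wh\psi(0)$.
\end{proof}

\subsection{The contact graph}

The \emph{contact graph} of $P$ joins points at distance exactly $r$. For $x\in P$ put
\[
 N_x=\{v:|v|=r,\ x+v\in P\},\qquad M_x=\sum_{v\in N_x}vv^{\mathsf T}.
\]

\begin{proposition}[Local structure]\label{prop:local}
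There are $\eps_0\in(0,r/2)$ and $c_0,c_1>0$ such that the following hold for every $P\in\X$.
\begin{enumerate}
\item[(a)] No distance in $P$ lies in $(r,r+\eps_0]$, and every point of $\R^d$ is within $r-\eps_0$ of $P$.
\item[(b)] For each $x\in P$ we have $\sum_{v\in N_x}v=0$ and $M_x\succeq c_0I$.
\item[(c)] For each ball $\Omega$, the average of $M_x$ over $P\cap R\Omega$ tends to $c_1I$ as $R\to\infty$.
\item[(d)] If $E$ is symmetric and $\ip{Ev}v=0$ for all $x\in P$ and $v\in N_x$, then $E=0$.
\end{enumerate}
Moreover, $\int|x|^2(|f|+|\wh f|)<\infty$.
\end{proposition}

\begin{proof}
(a) Apply \eqref{eq:basic} to $h(x)=f(\lambda x)$ with $\frac12<\lambda<1$. This gives
\[
 \lambda^{-d}\leq1+C\max_{\lambda r\leq t\leq r}f^+(t).
\]
Letting $\lambda\to1$ shows that $f(r)=0$ and $f'(r)<0$. So $f$ has no zero in some interval $(r,r+\eps_0]$. Next, $\sum_{y\in P}f^+(z-y)\geq1$ for almost every $z$, and hence for every $z$ by continuity. The sum has boundedly many nonzero terms, so one of them is at least $c$. Since $f(r)=0$, this proves the second claim after shrinking $\eps_0$.

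(b) For $|z|\leq\eps_0$, discard from $f*\omega_P(x+z)$ the nonpositive terms that come from points at distance greater than $r$ from $x$. We obtain, for small $z$,
\begin{equation}\label{eq:local}
 \sum_{v\in N_x}f(z-v)\geq1-f(z)=\int(1-\cos2\pi\ip z\xi)\wh f(\xi)\,d\xi\geq c|z|^2 .
\end{equation}
The left side is $C^2$ near $z=0$ and vanishes there. Its gradient $-r^{-1}f'(r)\sum v$ must therefore vanish. Its Hessian satisfies
\[
 \frac{f''(r)}{r^2}M_x+\frac{f'(r)}r\sum_{v\in N_x}\Big(I-\frac{vv^{\mathsf T}}{r^2}\Big)\succeq2cI,
\]
and the second term is negative semidefinite. This proves (b).

(c) Let $E$ be symmetric and $t$ small. Apply \eqref{eq:basic} to $h(x)=f(x+tEx)$ and the sets $P\cap R\Omega$. By (a), pairs of distinct points that are not in contact contribute nonpositive terms. So every limit point $M$ of the averages satisfies
\[
 t\,r^{-1}f'(r)\tr(EM)\geq-t\tr E-O(t^2).
\]
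Both signs of $t$ are allowed, and hence $M=rI/|f'(r)|$.

(d) By (a), the sets $(I\pm tE)^{1/2}P$ are $r$-separated for small $t$. If $E\neq0$, then $\det(I+tE)\det(I-tE)<1$, so one of them has more than one point per unit volume. This is impossible.

It remains to bound the moments. By \eqref{eq:local} and (b) we have $1-f(z)\leq C|z|^2$, and Fatou's lemma gives $\int|\xi|^2\wh f<\infty$. Applying \eqref{eq:basic} to $h(x)=f(x)\cos2\pi\ip ax$ and the sets $P\cap B_R$ gives $\wh f(a)\leq1$. Thus
\[
 \int_{|x|>r}|f(x)|(1-\cos2\pi\ip ax)\,dx\leq\int_{B_r}f(x)(1-\cos2\pi\ip ax)\,dx\leq C|a|^2,
\]
and Fatou's lemma applies again.
\end{proof}

\section{Crystallization}\label{sec:periodic}

\begin{theorem}[Crystallization]\label{thm:periodic}
There are finitely many tight configurations up to isometry, and each is a finite union of cosets of a lattice.
\end{theorem}

\subsection{Too many zeros}

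The proof of the next lemma is a simple case of Bourgain's argument for distances in sets of positive density~\cite{Bou86}.

\begin{lemma}[Long distances]\label{lem:distances}
Let $P_1,P_2\subset\R^d$ each meet every cube of side $L$, and let $\eps>0$. For all sufficiently large $\rho$, every ball of radius $3\rho$ contains points $x\in P_1$ and $y\in P_2$ with $\big||x-y|-\rho\big|<\eps$.
\end{lemma}

\begin{proof}
All estimates will depend only on $d,L,\eps$, so we may center the ball at $0$. Choose a point of $P_i$ in each cube of a grid of side $L$. Place on it a nonnegative bump of radius $\eps/3$ and integral $L^d$, and call the sum of these bumps $a_i$. Each $a_i$ is bounded, and its averages over large balls tend uniformly to $1$.

Put $b=(a_2-1)\mathbf 1_{B_{2\rho}}$. Let $\sigma$ and $\beta$ be the uniform probability measures on the sphere of radius $\rho$ and on $B_{\sqrt\rho}$. Then $\|b*\beta\|_2=o(\rho^{d/2})$. Also $\sup|\wh\sigma(1-\wh\beta)|\to0$, as one sees by separating the cases $|\xi|\leq\rho^{-3/4}$ and $|\xi|>\rho^{-3/4}$. Hence $\|b*\sigma\|_2=o(\rho^{d/2})$. Since $a_2*\sigma=1+b*\sigma$ on $B_\rho$, the integral $\int_{B_\rho}a_1\cdot(a_2*\sigma)$ is positive for large $\rho$.
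\end{proof}

\begin{proposition}[No band limit]\label{prop:noband}
Neither $f$ nor $\wh f$ has compact support.
\end{proposition}

\begin{proof}
Fix $P\in\X$ with $0\in P$. By Jensen's formula, a nonzero entire function of exponential type has $O(R)$ zeros in $[0,R]$. It therefore has zero-free intervals of some fixed length arbitrarily far out. If $\wh f$ has compact support, this applies to $t\mapsto f(t)$ and contradicts Lemma~\ref{lem:distances} with $P_1=P_2=P$.

Suppose that $f$ has compact support. Then there are a fixed smooth bump $\chi\geq0$ and arbitrarily large $\rho$ such that \eqref{eq:spectrum} applies to $\wh\psi(\xi)=\chi(|\xi|-\rho)$. Thus $\sum_{x\in P}\psi(x)=0$. On the other hand $\psi(0)\geq c\rho^{d-1}$. The Fourier transform of the unit sphere at radius $u\geq1$ has the form $\sum_\pm e^{\pm2\pi iu}a_\pm(u)$ with $a_\pm^{(j)}(u)=O(u^{-(d-1)/2-j})$. Integrating by parts $d+1$ times in $|\xi|$ gives $|\psi(x)|\leq C\rho^{(d-1)/2}|x|^{-d-1}$ for $|x|\geq r$. So the term $\psi(0)$ dominates the sum, a contradiction.
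\end{proof}

\subsection{Two kinds of flexibility}

Sliding part of a tight configuration would give $f$ compact support. Changing it on one side of a hyperplane would do the same to $\wh f$.

\begin{proposition}[Connectivity]\label{prop:connected}
The contact graph of every $P\in\X$ is connected, and its graph distance is comparable to Euclidean distance.
\end{proposition}

\begin{proof}
Suppose that $P=P_1\sqcup P_2$ with both parts nonempty and no contact between them. Given $z\in\R^d$, let $x$ be a nearest point of $P_i$. Then $\ip v{z-x}\leq r^2/2$ for all $v\in N_x$. These inner products sum to zero, so they are bounded in absolute value, and $M_x\succeq c_0I$ gives $|z-x|\leq C$. Thus Lemma~\ref{lem:distances} applies to $P_1$ and $P_2$.

For $|u|\leq\eps_0$ the set $(P_1+u)\cup P_2$ is still $r$-separated. Equation \eqref{eq:slack} holds along any sequence of such $u$, and hence uniformly in $u$. It follows that
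\[
 \sum_{x\in P_1\cap B_R}\ \sum_{y\in P_2\cap B_R}\ \int_{|u|\leq\eps_0}|f(x-y+u)|\,du=o(R^d).
\]
Fix a large $\rho$. By Lemma~\ref{lem:distances}, at least $c_\rho R^d$ of these pairs have $\big||x-y|-\rho\big|<\eps_0/2$. If $f(\rho)\neq0$, each contributes at least a fixed positive amount. So $f(\rho)=0$ for all large $\rho$, contrary to Proposition~\ref{prop:noband}.

If $P_n\to P$ in $\X$, then by Proposition~\ref{prop:local}(a) every finite contact path in $P$ is a limit of contact paths in $P_n$. By compactness, points at distance at most $3r$ in a tight configuration are joined by paths of bounded length. Since every point of $\R^d$ is within $r$ of $P$, the two metrics are comparable.
\end{proof}

\begin{proposition}[Half-space rigidity]\label{prop:halfspace}
If $P,P'\in\X$ and $\dist(x,P')\leq Ce^{-cx_1}$ for all $x\in P$, then $P=P'$.
\end{proposition}

\begin{proof}
Where $x_1$ is large, sending $x\in P$ to the nearest point $x'\in P'$ is injective. It also reaches every $z\in P'$ with $z_1$ large: some $x\in P$ has $|x-z|\leq r-\eps_0$, so $|x'-z|<r$ and $x'=z$. Hence, for $\phi\in C_c^\infty(\R^d)$, the function $h=\phi*(\omega_P-\omega_{P'})$ satisfies $|h(x)|\leq C\min(1,e^{-cx_1})$. By \eqref{eq:spectrum}, the distribution $\wh h$ vanishes on $\{\wh f\neq0\}$.

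Fix $\xi'\in\R^{d-1}$. Since $\wh f$ is radial and does not have compact support, it is nonzero on some open box $J\times U$ with $\xi'\in U$. For $\wh\psi\in C_c^\infty(U)$ put $H(t)=\int_{\R^{d-1}}h(t,y)\overline{\psi(y)}\,dy$. Then $|H(t)|\leq C\min(1,e^{-ct})$, and $\wh H=0$ on $J$. The integral $\int H(t)e^{-2\pi i\zeta t}dt$ is holomorphic for $0<\operatorname{Im}\zeta<c/2\pi$, and its distributional boundary value on $\R$ is $\wh H$. By the reflection principle it vanishes identically, so $H=0$. Thus $\wh h$ vanishes on $\R\times U$. As $\xi'$ and $\phi$ were arbitrary, $P=P'$.
\end{proof}

\subsection{A Liouville theorem}

A function $u$ on $P$ is \emph{harmonic} if $\sum_{v\in N_x}(u(x+v)-u(x))=0$ for all $x$. Affine functions are harmonic by Proposition~\ref{prop:local}(b).

The contact graph has bounded degree and is quasi-isometric to $\Z^d$. Such a graph satisfies volume doubling and the Poincar\'e inequality~\cite{CSC95}, and hence the elliptic Harnack inequality~\cite{Del97}. We need only the resulting H\"older estimate: there are $C,\theta>0$ such that every harmonic $u$ satisfies
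\begin{equation}\label{eq:holder}
 |u(x)-u(y)|\leq C\big(|x-y|/R\big)^\theta\max_{P\cap B_{CR}}|u|\qquad(x,y\in P\cap B_R).
\end{equation}
The following proof uses the compactness method of Avellaneda and Lin~\cite{AL87}.

\begin{lemma}[Liouville property]\label{lem:liouville}
Let $u$ be harmonic on $P\in\X$, and put $e(R)=\min_\ell\max_{P\cap B_R}|u-\ell|$, where $\ell$ ranges over affine functions. If $e(R)=O(R)$, then $u$ is affine.
\end{lemma}

\begin{proof}
Otherwise $e(R)>0$ for large $R$. Since $R^{-3/2}e(R)\to0$, there are powers of two $R_n\to\infty$ with $e(2^jR_n)\leq2^{3j/2}e(R_n)$ for all $j\geq0$. Let $\ell_n$ attain $e(R_n)$, and put $u_n(x)=(u-\ell_n)(R_nx)/e(R_n)$ on $P/R_n$. Comparing the best affine approximations on consecutive dyadic balls gives $|u_n(x)|\leq C(1+|x|)^{3/2}$. By \eqref{eq:holder}, a subsequence converges locally uniformly to a continuous function $U$ on $\R^d$. This function obeys the same growth bound, and its uniform distance on $B_1$ from the affine functions is at least $1$.

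Let $\phi\in C_c^\infty(\R^d)$. Symmetry of the graph, Taylor's formula, and $\sum v=0$ give
\begin{align*}
 0&=R_n^{2-d}\sum_{x\in P}u_n(x/R_n)\sum_{v\in N_x}\big[\phi((x+v)/R_n)-\phi(x/R_n)\big]\\
 &=\tfrac12R_n^{-d}\sum_{x\in P}u_n(x/R_n)\tr\big(M_x\nabla^2\phi(x/R_n)\big)+O(1/R_n).
\end{align*}
By Proposition~\ref{prop:local}(c), this tends to $\frac{c_1}2\int U\Delta\phi$. So $U$ is harmonic in the usual sense and has subquadratic growth. It is therefore affine, a contradiction.
\end{proof}

\subsection{Decay of strain}

Let $P,P'\in\X$ and $\eps\leq\eps_0/3$. Say that $P$ is \emph{$\eps$-close to $P'$ on $\Omega$} if each $x\in P\cap\Omega$ lies within $\eps$ of a point $x'\in P'$, which is then unique. By Proposition~\ref{prop:local}(a), the points $x,y$ are in contact if and only if $x',y'$ are. As in the proof of Proposition~\ref{prop:halfspace}, each $z\in P'$ with $B(z,r)\subset\Omega$ has the form $x'$. Thus $x\mapsto x'$ is harmonic at each $x$ with $B(x,3r)\subset\Omega$.

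Put $T=2r+3$. When $B(p,T)\subset\Omega$, define the \emph{strain} at $p$ by
\[
 \tau(p)=\min_g\ \max_{x\in P\cap B(p,T)}|x'-gx|\leq\eps,
\]
where $g$ ranges over the isometries of $\R^d$, and let $g_p$ be a minimizer. The convex hull of $P\cap B(p,T-2)$ contains $B(p,1)$. So an affine map bounded by $1$ on $P\cap B(p,T-2)$ is bounded by $C(1+|x-p|)$ everywhere. In particular,
\begin{equation}\label{eq:chain}
 |g_px-g_qx|\leq C\big(\tau(p)+\tau(q)\big)(1+|x-p|)\qquad(|p-q|\leq1).
\end{equation}

\begin{lemma}[Halving of strain]\label{lem:strain}
There are $\eps,R_1>0$ such that, whenever $P$ is $\eps$-close to $P'$ on $B(p,R_1+T)$, we have $\tau(p)\leq\frac12\sup_{|q-p|\leq R_1}\tau(q)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $P_n,P_n'$ with $p=0$, $\eps\to0$, and $R_1\to\infty$. Let $\tau_n>0$ be the strain at $0$. Then $\tau_n\to0$, and the strain on any fixed ball is eventually less than $2\tau_n$. Define
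\[
 u_n(x)=\frac{g_0^{-1}x'-x}{\tau_n},\qquad \ell_{n,q}(x)=\frac{g_0^{-1}g_qx-x}{\tau_n}.
\]
By \eqref{eq:chain}, these are locally bounded uniformly in $n$. Pass to a subsequence along which $P_n\to P\in\X$ and $u_n$ converges to a function $u:P\to\R^d$. This function is harmonic. Since contact lengths are preserved,
\begin{equation}\label{eq:flex}
 \ip{u(x+v)-u(x)}v=0\qquad(x\in P,\ v\in N_x).
\end{equation}

For each $q$, let $\ell_q$ be a limit point of $\ell_{n,q}$. It is an affine map with skew-symmetric linear part, and $|u-\ell_q|\leq2$ on $P\cap B(q,T-1)$. Hence $|\ell_p(q)-\ell_q(q)|\leq C$ when $|p-q|\leq1$, while $\ell_p(q)-\ell_p(p)$ is orthogonal to $q-p$. Summing along the segment from $y$ to $x$ gives
\begin{equation}\label{eq:korn}
 |\ip{u(x)-u(y)}{x-y}|\leq C|x-y|^2\qquad(x,y\in P).
\end{equation}

For large $R$, choose $y_0,\dots,y_d\in P$ within $r$ of $0,Re_1,\dots,Re_d$, and let $\ell$ be the affine map that agrees with $u$ at these points. By \eqref{eq:korn}, the symmetric part of $\nabla\ell$ is bounded independently of $R$. So $w=u-\ell$ also satisfies \eqref{eq:korn}, and $|\ip{w(x)}{x-y_i}|\leq CR^2$ for $x\in P\cap B_R$. Subtracting gives $|\ip{w(x)}{y_i-y_0}|\leq CR^2$, and hence $|w(x)|\leq CR$.

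Lemma~\ref{lem:liouville} now shows that $u(x)=Ax+b$. By \eqref{eq:flex} and Proposition~\ref{prop:local}(d), the matrix $A$ is skew-symmetric. The isometry $x\mapsto g_0(e^{\tau_nA}x+\tau_nb)$ then approximates $x'$ to within $o(\tau_n)$ on $P_n\cap B_T$. This contradicts the definition of $\tau_n$.
\end{proof}

Fix $\eps$ as in Lemma~\ref{lem:strain}.

\begin{corollary}[Exponential agreement]\label{cor:exp}
Suppose that $0\in P\cap P'$ and that $P$ is $\eps$-close to $P'$ on $B_R$, where $R\geq T$. Then there is $g\in O(d)$ with $\dist(gx,P')\leq Ce^{-c(R-|x|)}$ for all $x\in P$. The constants do not depend on $P,P',R$.
\end{corollary}

\begin{proof}
Iterating Lemma~\ref{lem:strain} gives $\tau(p)\leq Ce^{-c(R-|p|)}$ for $|p|\leq R-T$. Summing \eqref{eq:chain} along the segment from $0$ to $x$ gives $|x'-g_0x|\leq Ce^{-c(R-|x|)}$ for $|x|\leq R-T$. The case $x=0$ allows us to replace $g_0$ by its linear part. For $|x|>R-T$, use $\dist(gx,P')\leq r$.
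\end{proof}

The final step recenters at the first disagreement of two configurations, as in Boyle and Lind's construction of nonexpansive half-spaces~\cite{BL97}.

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
We claim that $\{P\in\X:0\in P\}$ consists of finitely many $O(d)$-orbits. If not, it contains sequences $P_n$ and $P_n'$ with the same limit such that $P_n$ and $P_n'$ lie in different orbits. Let $R_n$ be the supremum of those $R$ for which some $gP_n$, with $g\in O(d)$, is $\eps$-close to $P_n'$ on $B_R$. Then $R_n\to\infty$. Each $R_n$ is finite, since otherwise Corollary~\ref{cor:exp} gives $gP_n\subset P_n'$ for some $g$, and Proposition~\ref{prop:local}(a) gives equality.

Apply Corollary~\ref{cor:exp} with $R=R_n-1$. After replacing $P_n$ by an orthogonal image, we have
\[
 \dist(x,P_n')\leq Ce^{-c(R_n-|x|)}\qquad(x\in P_n).
\]
By the definition of $R_n$, some $z_n\in P_n\cap B_{R_n+1}$ has $\dist(z_n,P_n')>\eps$, and so $|z_n|=R_n+O(1)$. After rotating and passing to a subsequence, $z_n/|z_n|=-e_1$, $P_n-z_n\to P$, and $P_n'-z_n\to P'$. Since $|z_n|-|z_n+x|\to x_1$, the pair $P,P'$ satisfies the hypothesis of Proposition~\ref{prop:halfspace}. But $0\in P\setminus P'$. This contradiction proves the claim.

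For $P\in\X$, the sets $P-x$ with $x\in P$ therefore lie in finitely many $O(d)$-orbits. So the symmetry group of $P$ has finitely many orbits on $P$. It is discrete and cocompact, and by Bieberbach's theorem it contains a lattice of translations.
\end{proof}

\section{Reduction to Even Unimodular Lattices}\label{sec:lattice}

Call $D\subset\R$ \emph{periodic} if it is a nonempty finite union of cosets of $M\Z$ for some $M>0$. Let $\gap D$ be the largest distance between consecutive points of $D$.

\begin{theorem}[Uniqueness with double zeros]\label{thm:unique}
Let $d\geq5$, and let $f\not\equiv0$ be a continuous real radial function on $\R^d$ with $\int(1+|x|^2)(|f|+|\wh f|)<\infty$. Let $D,D'$ be periodic sets with $\gap D\leq\alpha$ and $\gap D'\leq1/\alpha$. Suppose that $F=F'=0$ at all sufficiently large points of $D$, and $G=G'=0$ at all sufficiently large points of $D'$. Then $D$ is a coset of $\alpha\Z$ and $D'$ is a coset of $\alpha^{-1}\Z$.
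\end{theorem}

\begin{proof}
The proof occupies Section~\ref{sec:unique}.
\end{proof}

Fix $P\in\X$ with $0\in P$, and let $\Lambda$ be its lattice of periods. Its spectrum is
\[
 \Sigma=\{\xi\in\Lambda^*:S(\xi)\neq0\},\qquad S(\xi)=\sum_{x\in P/\Lambda}e^{-2\pi i\ip x\xi}.
\]
Tightness implies that $f$ vanishes on $(P-P)\setminus\{0\}$ and that $\wh f$ vanishes on $\Sigma\setminus\{0\}$. We will show that these zeros satisfy the hypotheses of Theorem~\ref{thm:unique}.

\subsection{Rationality}

Parts (b) and (c) of Proposition~\ref{prop:local} say that $P$ is a standard realization of its contact graph, in the sense of Kotani and Sunada~\cite{KS01}. Such realizations are known to be rational, and we include the short proof.

\begin{lemma}[Rationality]
The set $P$ lies in $V=\Q\Lambda$, and a positive multiple of $Q$ takes rational values on $V$.
\end{lemma}

\begin{proof}
A $\Q$-linear map $\R^d\to\Q$ that kills $\Lambda$ restricts to a periodic harmonic function on $P$. It is constant by connectivity and the maximum principle. Hence $P\subset V$. If $B$ is a basis matrix of $\Lambda$, the average of $M_x$ over $P/\Lambda$ is therefore $BWB^{\mathsf T}$ with $W$ rational. This average equals $c_1I$, so $B^{\mathsf T}B=c_1W^{-1}$.
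\end{proof}

For the rest of this section we dilate $P$ and $f$ together so that $Q(V)\subset\Q$. Let $\A$ be the ring of finite adeles of $\Q$. Put $\|a\|=\prod_p|a_p|_p$, so that $\|t\|=1/|t|$ for $t\in\Q^\times$. Let $\chi$ be the continuous character of $\A$ with $\chi(t)=e^{2\pi it}$ for $t\in\Q$. A bar denotes closure in $V_\A=V\otimes\A$. Define
\[
 D=\Q\cap Q\big(\overline{P-P}\big),\qquad D'=\Q\cap Q\big(\overline\Sigma\big).
\]

Both $P-P$ and $\Sigma$ are finite unions of cosets $v+L$ of lattices $L\subset V$. Since $d\geq5$, the form $Q$ is isotropic over every $\Q_p$, and it is therefore an open map $V\otimes\Q_p\to\Q_p$. Also $Q(v+L_p)=\Z_p$ for almost all $p$. So $Q(v+\overline L)$ is compact and open, and $D$ and $D'$ are periodic.

A lattice coset in a positive definite rational quadratic space of dimension at least $5$ represents every sufficiently large rational number that it represents over all $\Z_p$ \cite[Theorem~4.9]{CO13}. Hence $F$ vanishes at all large points of $D$, and $G$ at all large points of $D'$. The sign conditions force $F'$ and $G'$, respectively, to vanish there too.

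\subsection{An uncertainty principle for gaps}

\begin{lemma}[Gaps]\label{lem:gaps}
We have $\gap D\cdot\gap D'\leq1$.
\end{lemma}

\begin{proof}
The function $\gamma=\sum_{x,y\in P/\Lambda}\mathbf 1_{x-y+\overline\Lambda}$ on $V_\A$ is nonnegative and locally constant, with support $\overline{P-P}$. Its Fourier transform with respect to $\chi(\ip v\xi)$ is supported on $\overline{\Lambda^*}$ and is a positive multiple of $|S|^2$ on $\Lambda^*$. So $\wh\gamma$ is also nonnegative, with support $\overline\Sigma$.

Choose $w=(w_p)\in V_\A$ with each $w_p$ primitive in $\Lambda_p$ and $Q(w_p)=0$. The map $v\mapsto\ip vw$ sends compact open sets to compact open subsets of $\A$. On a nonempty set of this kind, $\|\cdot\|$ attains a positive maximum. Put
\[
 I=\max_{v\in\overline{P-P}}\|\ip vw\|,\qquad J=\max_{\xi\in\overline\Sigma}\|\ip\xi w\|,\qquad\alpha=J/I.
\]
By symmetry it suffices to show that $\gap D\leq\alpha$.

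Let $v$ attain $I$. Then $y=\ip vw$ is invertible in $\A$. For $s\in\A$ put
\[
 v_s=v+y^{-1}(s-Q(v))\,w,\qquad \sigma(s)=\gamma(v_s),
\]
so that $Q(v_s)=s$. The function $\sigma$ is nonnegative, nonzero, locally constant, and compactly supported. By Fourier inversion for $\gamma$, it is a superposition of the characters $s\mapsto\chi(sy^{-1}\ip\xi w)$ with $\xi\in\overline\Sigma$. Hence $\wh\sigma(t)=0$ when $\|t\|>\alpha$.

Now $\nu=\sum_{s\in\Q}\sigma(s)\delta_s$ is a nonzero positive measure on $\R$, supported on $D$, with a rational period. Its Fourier coefficient at $t\in\Q$ is $\int_\A\sigma(s)\chi(-ts)\,ds=\wh\sigma(t)$. So $\nu$ has no frequencies in $0<|t|<1/\alpha$.

Suppose that $\gap D>\alpha$. After an affine change of variable, $\nu$ has no frequencies in $0<|t|<1$ and is supported on $\{4s^2\geq1+\eps\}$ for some $\eps>0$. The function
\[
 \phi_\eps(s)=\frac{(1+\eps-4s^2)\cos^2\pi s}{(1-4s^2)^2}
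\]
is integrable, and its Fourier transform vanishes for $|t|\geq1$. Poisson summation over $\Z+\frac12$ gives $\int\phi_0=0$, so $\int\phi_\eps>0$. Therefore $\int\phi_\eps\,d\nu>0$. This is impossible, since $\phi_\eps\leq0$ on the support of $\nu$.
\end{proof}

\begin{proposition}[Lattice structure]\label{prop:even}
In the normalization of Section~\ref{sec:tight}, every tight configuration containing $0$ is an even unimodular lattice.
\end{proposition}

\begin{proof}
Both $D$ and $D'$ contain $0$. Theorem~\ref{thm:unique} and Lemma~\ref{lem:gaps} give $D=\alpha\Z$ and $D'=\alpha^{-1}\Z$. After another dilation, $Q$ is integral on $P-P$ and on $\Sigma$. The lattice $L$ generated by $P$ is then even. The set $\Sigma$ contains $0$ and is invariant under $L^*$, so $L^*$ is even as well. Hence $L=L^*$.

For $\xi\in\Sigma$ and $x\in L$ we have $\ip\xi x=Q(\xi+x)-Q(\xi)-Q(x)\in\Z$. So $\omega_P$ is $L$-periodic, and $P=L$. Finally, $P$ has one point per unit volume both before and after the two dilations, so their composite is trivial.
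\end{proof}

\section{Even Unimodular Lattices}\label{sec:even}

We now know that $4\mid k$ and that some even unimodular lattice $\Lambda$ is tight. In particular, $\Lambda$ is a densest packing of $\R^d$. Its least nonzero value of $Q$ is $m=r^2/2$, and $F$ and $G$ vanish at all its nonzero values of $Q$. The theory of modular forms gives $m\leq\lfloor k/12\rfloor+1$ \cite[Chapter~7]{SPLAG}.

\emph{Assume that $d\neq8,24$.} Then $\lfloor k/12\rfloor+1\leq k/8$, and so
\begin{equation}\label{eq:m}
 m\leq k/8 .
\end{equation}
This is the step that fails for $E_8$ and the Leech lattice.

Put $g=\wh f-f$. Then $\wh g=-g$, $\int g=0$, and $g\geq0$ where $Q\geq m$. Also $g\not\equiv0$, since otherwise $f$ would have compact support.

\subsection{No missing norms}

The first lemma is Edwin's lower bound for sign uncertainty~\cite{Edw25}, in an explicit form.

\begin{lemma}[Minimal norm]\label{lem:mu}
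The number $\mu=4\pi m-k$ is at least $\log(\sqrt{2\pi k}/4)$.
\end{lemma}

\begin{proof}
Scale $g$ so that $\|g\|_2=1$. Beckner's entropy inequality~\cite{Bec75} states that $-\int g^2\log g^2-\int\wh g^{\,2}\log\wh g^{\,2}\geq d\log(e/2)$. With Jensen's inequality, it gives $\|g\|_1\geq\exp(-\frac12\int g^2\log g^2)\geq(e/2)^{k/2}$. On the other hand, $\|g\|_1=2\int g^-\leq2(\vol B_r)^{1/2}$, and $\vol B_r=(2\pi m)^k/k!$. By Stirling's formula, $e^\mu\geq(4\pi m/k)^k\geq\sqrt{2\pi k}/4$.
\end{proof}

Two known packings improve this bound \cite[Chapter~1, Table~1.3]{SPLAG}. In dimension $48$ there is a unimodular lattice of minimal norm $6$, so $m\geq3$ if $k=24$. In dimension $96$ there is a packing of center density greater than $2^{52}$, whereas $m=4$ gives $2^{48}$. So $m\geq5$ if $k=48$.

\begin{lemma}[No missing norms]\label{lem:norms}
Every integer $N\geq k/8$ is a value of $Q$ on $\Lambda$.
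\end{lemma}

\begin{proof}
Write the theta series of $\Lambda$ as $E_k+h$, where $E_k=1+\sum e_nq^n$ is the Eisenstein series and $h=\sum h_nq^n$ is a cusp form of weight $k$ for $SL_2(\Z)$. The coefficient $e_n$ is a fixed positive multiple of $\sigma_{k-1}(n)$. If $k=8$, then $h=0$ and we are done. So let $k\geq16$, and suppose that $N$ is not represented. Then $\mu>0$, $N>m$, and $h_N=-e_N$. Also $h_n\geq-e_n$ for all $n$, with equality for $n<m$. Put
\[
 U=\max_{x\in\R,\,y>0}y^{k/2}|h(x+iy)|>0,\qquad b_n=h_ne^{-2\pi n},\qquad v_n=\frac{4\pi n}k,
\]
\[
 \beta_n=(v_ne^{1-v_n})^{k/2},\qquad \lambda_n=\min(1,n/N)^{k/2-1}.
\]
We bound the coefficients in terms of $U$, and then $U$ in terms of the coefficients.

Integrating at height $1/v_n$ gives Hecke's bound $|h_n|\leq U(ev_n)^{k/2}$, that is, $|b_n|\leq U\beta_n$. For $n<N$ we also have $h_n^-\leq e_n\leq\zeta(k-1)(n/N)^{k-1}|h_N|$. Therefore
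\begin{equation}\label{eq:neg}
 b_n^-\leq1.001\,U\lambda_n\beta_n\qquad(n\geq1).
\end{equation}
Differentiating $h(i/y)=y^kh(iy)$ at $y=1$ gives $\sum b_n(4\pi n-k)=0$. If $b_n>0$, then $n\geq m$ and $4\pi n-k\geq\mu$. Hence
\begin{equation}\label{eq:pos}
 \sum_nb_n^+\leq\frac1\mu\sum_{v_n>1}b_n^-(4\pi n-k).
\end{equation}

Let $M(y)=\max_x|h(x+iy)|$. By modular invariance, $U=y_0^{k/2}M(y_0)$ for some $y_0\geq\sqrt3/2$. The function $\log M$ is convex. It lies below $\log U-\frac k2\log y$ and touches it at $y_0$, so its slope there is $-k/2y_0$. If $y_0<1$, it follows that
\[
 \log U\leq\log M(1)+\tfrac k2\big(\log y_0+1/y_0-1\big)\leq\log M(1)+0.0055k.
\]
In all cases, then, $U\leq e^{0.0055k}\sup_{y\geq1}y^{k/2}M(y)$. For $y\geq1$, the quantity $y^{k/2}|h_n|e^{-2\pi ny}$ is at most $|b_n|$ if $v_n>1$, and at most $b_n^-/\beta_n$ if $v_n<1$. Insert \eqref{eq:neg} and \eqref{eq:pos}, and divide by $U$:
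\begin{equation}\label{eq:numeric}
 1\leq1.001\,e^{0.0055k}\bigg[\sum_{v_n<1}\lambda_n+\sum_{v_n>1}\lambda_n\beta_n\Big(1+\frac{4\pi n-k}\mu\Big)\bigg].
\end{equation}
We show that this is false. The right side decreases as $m$ and $N$ increase. For $k\leq36$, direct evaluation gives the following bounds, in which the terms with $n\geq8$ total less than $0.001$:
\[
\begin{array}{c|cccccc}
k&16&20&24&28&32&36\\ \hline
m\geq&2&2&3&3&3&3\\
N\geq&3&3&4&4&4&5\\
\text{right side of \eqref{eq:numeric}}\leq&0.13&0.48&0.08&0.25&0.86&0.84
\end{array}
\]

Let $k\geq40$, and use $n/N\leq2v_n/\pi$. The first sum contributes less than $0.001$ to the right side of \eqref{eq:numeric}. The terms of the second sum are at most $\Psi(v_n)$, where
\[
 \Psi(v)=\min(1,2v/\pi)^{k/2-1}(ve^{1-v})^{k/2}\big(1+k(v-1)/\mu\big).
\]
On $(1,\pi/2)$ we have $(\log\Psi)'\geq2(k-1)/\pi-k/2$. On $(\pi/2,\infty)$ we have $-(\log\Psi)'\geq k/2-k/\pi-1/(\pi/2-1)$. Both lower bounds exceed $1.5k/4\pi$. Thus $\Psi(v_n)\leq\Psi(\pi/2)e^{-1.5|n-k/8|}$, and the second sum is at most $\coth(0.75)\Psi(\pi/2)$. So the right side of \eqref{eq:numeric} is at most
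\[
 1.58\,e^{-0.054k}(1+0.571k/\mu)+0.001 .
\]
Since $m$ is an integer greater than $k/4\pi$, and $m\geq5$ when $k=48$, we have $\mu\geq6$ for $40\leq k\leq56$ and $\mu\geq2.8$ for $60\leq k\leq68$. Lemma~\ref{lem:mu} gives $\mu\geq1.6$ for $k\geq72$. With these values of $\mu$, the bound decreases in $k$ on each of the three ranges and is less than $0.9$ at the left endpoint.
\end{proof}

\subsection{An alternating summation formula}

The sum below is attached to the modular form $(\theta_2\theta_4)^k$. Its nodes include the progression $d/16+\frac12+\Z_{\geq0}$ that appears in the work of Hartman, Maz\'a\v c, and Rastelli~\cite{HMR19}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cases $d=3,4$ are in~\cite{Li}. For $d\geq5$ with $d\neq8,24$, we derive a contradiction from the standing assumption $\Delta_d=\LP_d$.

By Lemma~\ref{lem:norms}, $F$ and $G$ vanish at all integers $N\geq k/8$. Lemma~\ref{lem:radial} with $j=k+1$, together with Rolle's theorem, gives $|F(s)|+|G(s)|=O(s^{-k-1/4})$. So $g(x)=O(|x|^{-d-1/2})$, and Poisson summation applies:
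\[
 \sum_{x\in(\Z+\frac12)^k\times\Z^k}(-1)^{x_{k+1}+\dots+x_d}g(x)
 =\sum_{\xi\in\Z^k\times(\Z+\frac12)^k}(-1)^{\xi_1+\dots+\xi_k}\wh g(\xi).
\]
Since $g$ is radial and $\wh g=-g$, the right side is the negative of the left side. Both are therefore zero.

On the left, $Q(x)$ takes exactly the values in $k/8+\frac12\Z_{\geq0}$, by the four-square theorem, and the sign is $(-1)^{2(Q(x)-k/8)}$. The terms with $Q(x)\in\Z$ vanish. The terms with $Q(x)\in\Z+\frac12$ all carry the same sign, and $g(x)\geq0$ for each of them by \eqref{eq:m}. So these terms vanish too. As $G\geq0\geq F$ on $[m,\infty)$, both $F$ and $G$ have double zeros at all large points of $\frac12\Z$. This contradicts Theorem~\ref{thm:unique} with $D=D'=\frac12\Z$ and $\alpha=1$.
\end{proof}

\section{Fourier Uniqueness with Double Zeros}\label{sec:unique}

Here we prove Theorem~\ref{thm:unique}, using only Lemma~\ref{lem:radial} from the earlier sections. We follow the plan of Kulikov, Nazarov, and Sodin~\cite{KNS}, who built on work of Ramos and Sousa~\cite{RS22}: a Wirtinger inequality gives Gaussian decay, and the theory of entire functions finishes the proof. To make full use of double zeros, we work with $F'$ and $G'$ in dimension $d+4$.

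Dilate so that $\alpha=1$. Suppose, for a contradiction, that $D$ or $D'$ has two consecutive points at distance less than $1$.

\subsection{Shifting the dimension}

\begin{lemma}[Dimension shift]\label{lem:shift}
On $\R^{d+4}$ put $\phi=F'\circ Q$ and $\phi^*=G'\circ Q$. Then $(1+|x|^2)\phi$ and $(1+|x|^2)\phi^*$ are square integrable, and $\wh\phi=\phi^*$.
\end{lemma}

\begin{proof}
Since $k\geq5/2$, Lemma~\ref{lem:radial} gives $F^{(4)}(s)=O(s^{-3})$ as $s\to\infty$. The large zeros of $F$ have bounded gaps, so $F''(s)=O(s^{-3})$ by Rolle's theorem. Between consecutive large points of $D$ we have $\int|F'|^2=-\int FF''$. As $F'$ is bounded, it follows that
\[
 \int_0^\infty|F'|^2(1+s^2)s^{k+1}ds\leq C+C\int_0^\infty|F|s^k\,ds<\infty.
\]
The same holds for $G$.

Put $A_F(y)=\int_0^\infty F(s)e^{-2\pi ys}s^{k-1}ds$. Pairing $f$ with Gaussians gives $A_F(y)=y^{-k}A_G(1/y)$. With $\vartheta=y\,d/dy$, integration by parts gives
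\[
 B_F(y):=\int_0^\infty F'(s)e^{-2\pi ys}s^{k+1}ds=\frac{\vartheta(\vartheta+k)A_F(y)}{2\pi y}.
\]
The operator $\vartheta(\vartheta+k)$ commutes with $A(y)\mapsto y^{-k}A(1/y)$, so $B_F(y)=y^{-k-2}B_G(1/y)$. This says that $\wh\phi-\phi^*$ is orthogonal to all centered Gaussians on $\R^{d+4}$. Their span is dense in the radial part of $L^2$.
\end{proof}

\subsection{Gaussian decay}

Let $M$ be a period of $D$, fix $s_0\in D$, and call the intervals $s_0+M[j,j+1]$ \emph{cells}. On each far cell, $u=F'$ belongs to the space $\mathcal E$ of real $H^2$ functions that vanish on $D$ and have integral zero between consecutive points of $D$.

\begin{lemma}[Wirtinger inequality]\label{lem:wirtinger}
There is $a\geq1$ such that $2\pi\|u'\|_2\leq\|u''\|_2$ and $(2\pi a)^2\|u\|_2\leq\|u''\|_2$ for all $u\in\mathcal E$. If $D$ is not a coset of $\Z$, we may take $a>1$.
\end{lemma}

\begin{proof}
Let $J$ be the interval between two consecutive points of $D$. Wirtinger's inequality for periodic functions of mean zero gives $2\pi\|u\|_J\leq|J|\,\|u'\|_J$, and integration by parts gives $\|u'\|_J^2\leq\|u\|_J\|u''\|_J$. Since $|J|\leq1$, both claims hold with $a=1$.

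The infimum of $\|u''\|_2/\|u\|_2$ over $\mathcal E$ is attained, by the compactness of $H^2\subset C^1$. If it equals $4\pi^2$, a minimizer vanishes on each $J$ with $|J|<1$ and is a multiple of $\sin2\pi(s-\min J)$ on every other $J$. If a short interval exists, continuity of $u'$ forces $u=0$, which is absurd.
\end{proof}

\begin{proposition}[Gaussian decay]\label{prop:gauss}
We have $|F(s)|+|G(s)|\leq Ce^{-cs}$ for $s\geq0$.
\end{proposition}

\begin{proof}
Let $a$ and $a'$ be the constants of Lemma~\ref{lem:wirtinger} for $D$ and $D'$, so that $aa'>1$. A dilation of $f$ multiplies them by reciprocal factors. For this proof we may therefore assume that $a=a'>1$, with $\|u'\|_2\leq C\|u''\|_2$ on each far cell.

Put $n=d+4$. For $X,\Xi\in\R^n$ define
\[
 \varphi_X(x)=2^{n/4}e^{-\pi|x-X|^2},\qquad H(X,\Xi)=\big|\wh{\phi\varphi_X}(\Xi)\big|^2 .
\]
Replacing $\phi$ by $\wh\phi$ exchanges $X$ and $\Xi$ in $H$. We have
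\[
 \int H\,d\Xi=\|\phi\varphi_X\|_2^2,\qquad \int|\Xi|^4H\,d\Xi=(2\pi)^{-4}\|\Delta(\phi\varphi_X)\|_2^2,
\]
and $(|X|^4+|\Xi|^4)H$ is integrable by Lemma~\ref{lem:shift}. With $u=F'$ and its derivatives evaluated at $Q(x)$,
\[
 \Delta(\phi\varphi_X)=\varphi_X\Big[|x|^2u''+\big(n-4\pi\ip x{x-X}\big)u'+\big(4\pi^2|x-X|^2-2\pi n\big)u\Big].
\]

Fix a small $\eps>0$, and let $|X|$ be large. The cells cut each ray from the origin into segments. Let $\Omega$ be the union of the segments that meet $B(X,\eps|X|)$. They have length $O(1/|X|)$, so $\Omega\subset B(X,2\eps|X|)$. In polar coordinates with $s=Q(x)$, the measure $\varphi_X^2\,dx$ has density $\varphi_X^2|x|^{n-2}$, which varies by a factor $1+O(\eps)$ along each segment. We may thus apply Lemma~\ref{lem:wirtinger} segment by segment. The coefficients of $u'$ and $u$ above are $O(\eps|X|^2)$ on $\Omega$, so
\[
 \|\Delta(\phi\varphi_X)\|_{L^2(\Omega)}\geq(1-O(\eps))|X|^2\|u''\varphi_X\|_{L^2(\Omega)}
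 \geq(1-O(\eps))(2\pi a|X|)^2\|\phi\varphi_X\|_{L^2(\Omega)}.
\]
Outside $\Omega$ we have $\varphi_X\leq Ce^{-\pi\eps^2|X|^2}$. For $\eps$ small enough, we obtain $A>1$ such that
\[
 \int\big(A|X|^4-|\Xi|^4\big)H\,d\Xi\leq Ce^{-c|X|^2}
\]
for all large $|X|$. The same holds with $X$ and $\Xi$ exchanged. Integrate these two inequalities over $|X|>R$ and $|\Xi|>R$, respectively, and add:
\[
 \iint\Big[\big(A|X|^4-|\Xi|^4\big)\mathbf 1_{|X|>R}+\big(A|\Xi|^4-|X|^4\big)\mathbf 1_{|\Xi|>R}\Big]H\leq Ce^{-cR^2}.
\]
The bracket is at least $(A-1)R^4$ where $\max(|X|,|\Xi|)>R$, and it is zero elsewhere. Hence
\[
 \int_{|x|>R}|\phi|^2\leq2\iint_{|X|>R}H\leq Ce^{-cR^2}.
\]
Integrating $F'$ from the nearest zero of $F$ gives the claim for $F$. The argument for $G$ is the same.
\end{proof}

\subsection{Counting zeros}

For an entire function $\Phi\not\equiv0$ of exponential type, put $h_\Phi(\theta)=\limsup_{t\to\infty}t^{-1}\log|\Phi(te^{i\theta})|$. We use three classical facts~\cite{Lev96}. The indicator $h_\Phi$ is finite, continuous, and trigonometrically convex. An entire quotient of two functions of exponential type has exponential type. If $s_j>0$ and $j/s_j\to\delta$, then $\prod(1-s^2/s_j^2)$ has exponential type, and the logarithm of its modulus is $(\pi\delta|\sin\theta|+o(1))|s|$ on each nonreal ray $\arg s=\theta$.

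\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We return to the normalization $\alpha=1$. Suppose that $|G(s)|\leq Ce^{-2\pi\sigma s}$ for $s\geq0$, where $\sigma>0$. By Fourier inversion, $z\mapsto f(ze_1)$ is an even entire function bounded by $Ce^{\pi(\operatorname{Im}z)^2/\sigma}$. So $F$ is entire, with $|F(s)|\leq Ce^{\pi(|s|-\operatorname{Re}s)/\sigma}$. By Proposition~\ref{prop:gauss}, both $F$ and $G$ are therefore nonzero entire functions of exponential type.

Now define $\sigma>0$ by $-2\pi\sigma=\max(h_F(0),h_G(0))$, and assume by symmetry that $F$ attains the maximum. The estimate above, applied with any smaller exponent, gives
\[
 h_F(0)=-2\pi\sigma,\qquad h_F(\theta)\leq\pi(1-\cos\theta)/\sigma .
\]
Apply trigonometric convexity between $0$ and $\pm\theta_0$, where $\theta_0=2\arctan\sigma$. This yields
\begin{equation}\label{eq:indicator}
 h_F(\theta)\leq h_F(0)\cos\theta+(2\pi-\pi\sigma^2)|\sin\theta|\qquad(|\theta|\leq\theta_0).
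\end{equation}

Choose $\delta\in(0,1)$ with $2\delta>2-\sigma^2$. Since $\gap D\leq1$, for each large $j$ there is a double zero $s_j$ of $F$ in $[j/\delta,j/\delta+1]$, and these zeros are distinct. The function $\Phi=F/\prod_j(1-s^2/s_j^2)^2$ is entire of exponential type, with $h_\Phi(\theta)=h_F(\theta)-2\pi\delta|\sin\theta|$. By \eqref{eq:indicator},
\[
 h_\Phi(\theta)+h_\Phi(-\theta)<2h_\Phi(0)\cos\theta
\]
for small $\theta>0$. This contradicts trigonometric convexity.
\end{proof}

\end{document}
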